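\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\Sy}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}

\begin{document}

\title[Existence and nonregularity in nonlinear elastostatics]{On existence and nonregularity for the equilibrium equations of nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

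\begin{abstract}
We prove an $h$-principle for the equilibrium equations of finite elasticity in two and three dimensions. It covers every isotropic incompressible material with a strictly rank-one convex, superlinear stored energy, as well as compressible neo-Hookean materials with a logarithmic or power barrier. For any bounded body force, every admissible $C^1$ deformation is a uniform limit of Lipschitz homeomorphisms that have the same boundary values, solve the equations weakly and are nowhere $C^1$. This gives existence for large data and shows that partial regularity of weak solutions fails for the standard models of rubber elasticity. The proof uses convex integration along $T_N$-type configurations that do not close up, but return to a recurrent set with a higher pressure.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\in\{2,3\}$. We write $\M$ for the real $d\times d$ matrices, with Euclidean norm $|A|$ and operator norm $\|A\|$, and $\Sy$ for the symmetric ones. The elastic energy of a deformation $u$ of a bounded domain $\Omega\subset\R^d$ is
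\[
\mathcal E(u)=\int_\Omega W(Du(x))\,dx.
\]
We study two classes of stored energies $W$.

\begin{itemize}
\item[\bf (I)] \emph{Isotropic incompressible materials.} Here $W\in C^1(SL(d))$ depends only on the singular values, is strictly convex on the rank-one lines in $SL(d)$, and satisfies $W(F)/|F|\to\infty$ as $|F|\to\infty$. We extend $W$ to a $C^1$ function near $SL(d)$.
\item[\bf (C)] \emph{Compressible neo-Hookean materials.} Here $W(F)=\frac12|F|^2+h(\det F)$ on $GL^+(d)$, where $h\in C^2(0,\infty)$, $h''>0$ and, for some $r\ge1$ and $h_0>0$,
\[
\lim_{J\to\infty}h'(J)=\infty,\qquad \lim_{J\to0}J^{r+1}h''(J)=h_0.
\]
\end{itemize}

Class (I) contains the neo-Hookean energy $\frac12|F|^2$, the Mooney--Rivlin energies and, more generally, the Ogden energies
\[
\sum_i a_i\tr(F^TF)^{\alpha_i/2}+\sum_j b_j\tr(F^TF)^{-\beta_j/2}\quad(a_i>0,\ \alpha_i>1,\ b_j\ge0,\ \beta_j\ge1).
\]
Class (C) contains the usual choices $h(J)=-\log J+\kappa(J-1)^2$ and $h(J)=J^{-s}+\kappa J^2$ with $s,\kappa>0$. See {\sc Ciarlet} \cite{Ci} and {\sc Ogden} \cite{Og} for these models.

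Throughout, $f\in L^\infty(\Omega;\R^d)$ is a body force and $\bar u$ is an \emph{admissible deformation}. This means that $\bar u$ is a $C^1$ diffeomorphism of a neighborhood of $\bar\Omega$ onto an open set, with $\det D\bar u>0$ and, in case (I), $\det D\bar u=1$. The displacement problem of elastostatics is
\begin{equation}\label{bvp}
\dv S+f=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=\bar u.
\end{equation}
In case (C), $S=DW(Du)$ and $\det Du>0$. In case (I), $S=DW(Du)-p\cof Du$ with an unknown pressure $p$, and $\det Du=1$. A Lipschitz map $u$ with these boundary values is a \emph{weak solution} if the condition on $\det Du$ holds almost everywhere, $S$ is integrable and
\begin{equation}\label{weak}
\int_\Omega S:D\varphi\,dx=\int_\Omega f\cdot\varphi\,dx\qquad\forall\,\varphi\in C_c^\infty(\Omega;\R^d).
\end{equation}

We address two questions: whether \eqref{bvp} has a weak solution when the data are large, and whether injective Lipschitz weak solutions have any partial regularity. The answers are yes and no, respectively.

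\begin{thm}\label{mainI}
Let $W$ be of class {\rm(I)}. For all $\bar u$, $f$ and $\epsilon>0$, problem \eqref{bvp} has a weak solution $u$ such that
\begin{itemize}
\item[(a)] $u\colon\bar\Omega\to\bar u(\bar\Omega)$ is a bi-Lipschitz homeomorphism and $\|u-\bar u\|_{L^\infty}<\epsilon$;
\item[(b)] $p\in L^q(\Omega)$ for all $q<\infty$;
\item[(c)] the essential oscillation of $Du$ on every nonempty open subset of $\Omega$ is at least a fixed positive number.
\end{itemize}
\end{thm}

\begin{thm}\label{mainC}
Let $W$ be of class {\rm(C)}. For all $\bar u$, $f$ and $\epsilon>0$, problem \eqref{bvp} has a weak solution $u$ such that
\begin{itemize}
\item[(a)] $u\colon\bar\Omega\to\bar u(\bar\Omega)$ is a Lipschitz homeomorphism and $\|u-\bar u\|_{L^\infty}<\epsilon$;
\item[(b)] $u^{-1}\in W^{1,q}$, and $1/\det Du$, $W(Du)$ and $DW(Du)$ belong to $L^q(\Omega)$, for all $q<\infty$;
\item[(c)] $u$ is not $C^1$ on any nonempty open subset of $\Omega$.
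\end{itemize}
\end{thm}

In both theorems the proof gives a Lipschitz constant for $u$ that is independent of $\epsilon$.

Concerning existence, the implicit function theorem solves \eqref{bvp} for small data; see \cite{Ci}. For large data, {\sc Ball} \cite{Ba1} obtained minimizers of coercive polyconvex energies. The singularity of $W$ obstructs the derivation of \eqref{weak} for them; this difficulty, and other forms of the equilibrium equations that minimizers do satisfy, are discussed in {\sc Ball} \cite{Ba2}. For incompressible minimizers, {\sc Chaudhuri \& Karakhanyan} \cite{CK} constructed a pressure under additional regularity hypotheses. We know of no earlier result that solves \eqref{bvp} for general large data in either class.

Concerning regularity, {\sc Evans \& Gariepy} \cite{EG} proved partial regularity of nondegenerate Lipschitz area-preserving minimizers. Nowhere $C^1$ Lipschitz critical points were found by {\sc M\"uller \& \v Sver\'ak} \cite{MS2} for a quasiconvex integrand and by {\sc Sz\'ekelyhidi} \cite{Sz} for a polyconvex one; see \cite{LY,MaS} for extensions. {\sc Yan} \cite{Ya} obtained such solutions for polyconvex gradient flows; see also \cite{GKY}. The integrands in these examples are built to contain a chosen $T_N$-configuration, and neither frame indifference nor preservation of orientation is imposed.

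For prescribed integrands with symmetries, several results point toward rigidity instead. See {\sc Kirchheim, M\"uller \& \v Sver\'ak} \cite{KMS}, {\sc Tione} \cite{Ti} and {\sc Guerra \& Tione} \cite{GT1} for functions of the determinant, {\sc Hirsch, Mooney \& Tione} \cite{HMT} for the two-dimensional area, and \cite{GT2} for stationary points of conformally invariant energies. The irregular maps of {\sc Sivaloganathan \& Spector} \cite{SS} and {\sc Duse} \cite{Du} solve the energy--momentum equations but not \eqref{weak}. Convex integration in elastodynamics is studied by {\sc Mao \& Qu} \cite{MQ}.

For strictly quasiconvex energies on star-shaped domains, {\sc Knops \& Stuart} \cite{KS} showed that smooth solutions with $f=0$ and affine boundary values are affine. Weak solutions behave differently.

\begin{cor}
Let $W$ be of class {\rm(I)} or {\rm(C)} and let $\bar u(x)=x$. If $f=0$, then \eqref{bvp} has infinitely many injective Lipschitz weak solutions. If $f$ is not a gradient, then the set of weak solutions is not sequentially weakly* closed in $W^{1,\infty}$.
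\end{cor}

\begin{proof}
Letting $\epsilon\to0$ gives solutions, all different from $\bar u$, that converge weakly* to $\bar u$. The map $\bar u$ can itself be a solution only if $f$ is a gradient.
\end{proof}

Our strategy is that of \cite{Ya}, which builds on \cite{Gr,MS2,Sz}. We rewrite the equation as a differential relation, construct an open set of subsolution states from $T_N$-type configurations, and produce strongly convergent subsolutions that retain their local oscillations. The unknowns are the inverse deformation $w=u^{-1}$ and the symmetric Cauchy stress $T$ on $\Omega^*=\bar u(\Omega)$. The relation is
\begin{equation}\label{pdr}
\dv T+g_w=0,\qquad (Dw,T)\in\K,\qquad\text{where } g_w=(f\circ w)\det Dw,
\end{equation}
and $\K$ is the constitutive set.

Here $\K$ is given to us, and it may contain no $T_N$-configuration at all (see Remark \ref{noTN}). We therefore use chains that need not close. Their key feature is the Poynting effect: a large simple shear produces a normal stress much larger than its shear stress. This lets us steer both the strain and the deviatoric stress back into a prescribed open set, while the pressure drifts. The volume that remains to be treated decays geometrically, whereas the pressure grows at most polynomially.

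Unbounded chains of this sort are related to the staircase laminates of {\sc Faraco} \cite{Fa}; see also \cite{AFS}. Convex integration with a determinant constraint goes back to \cite{MS1}, and we localize volume-preserving waves by flows, as in {\sc Conti} \cite{Co}.

Finally, we note that our solutions are not claimed to minimize the energy or to satisfy the energy--momentum equations. We also do not decide whether Lipschitz solutions with bounded stress are partially regular.

\section{The constitutive sets and associated paths}

Let $Z=SL(d)\times\Sy$ in case (I) and $Z=GL^+(d)\times\Sy$ in case (C). Open subsets of $Z$ are understood in the relative topology. For $z=(G,T)\in Z$ we always write $F=G^{-1}$, and we set $Z_L=\{z\in Z:|F|<L\}$.

In case (I), let $\hat T(F)=\dev(DW(F)F^T)$, where $\dev$ denotes the trace-free part. By isotropy, $\hat T(F)$ is symmetric and commutes with $FF^T$. We define
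\[
\K=\{(G,T)\in Z:\dev T=\hat T(F)\}.
\]
In case (C), let $\rho=\det G$, $B=\rho FF^T$ and $P(\rho)=-h'(1/\rho)$, and define
\[
\K=\{(G,T)\in Z:T=B-P(\rho)I\}.
\]
The function $P$ is increasing, $P(0+)=-\infty$, and
\begin{equation}\label{P}
P'(\rho)\sim h_0\rho^{r-1},\qquad P(\rho)\sim h_0\rho^r/r\qquad(\rho\to\infty).
\end{equation}
Here $a\sim b$ means $a/b\to1$. We write $a\asymp b$ if $a/b$ stays between two positive constants.

For a unit vector $n$, let $Q_n=I-n\otimes n$ and
\[
\Lambda_n=\{(\xi\otimes n,E):\xi\in\R^d,\ E\in\Sy,\ En=0\}.
\]
A segment parallel to $\Lambda_n$ with endpoints in $Z$ lies in $Z$. Given $z$ and $n$, we write $s=Q_nTn$ for the shear traction.

\begin{lem}\label{proj}
For $z\in Z$, the set $(z+\Lambda_n)\cap\K$ consists of one point $\pi_n(z)=(G',T')$, which depends continuously on $(n,z)$.
\end{lem}

\begin{proof}
In case (I), we must have $G'=G(I-a\otimes n)$ with $a\perp n$, so that $F'=(I+a\otimes n)F$. The function $a\mapsto W(F')$ is strictly convex and superlinear on $n^\perp$, and its gradient is $Q_n\hat T(F')n$. Hence exactly one $a$ satisfies
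\begin{equation}\label{aI}
Q_n\hat T\big((I+a\otimes n)F\big)n=s.
\end{equation}
The equation $n\cdot T'n=n\cdot Tn$ then determines $\tr T'$. By superlinearity $a$ is locally bounded, so uniqueness gives continuity.

In case (C), write $G'=G(I+c\otimes n)$ with $\omega=1+c\cdot n>0$. Put $\alpha=n\cdot Bn$ and $\Pi=B-\alpha^{-1}Bn\otimes Bn$, so that $\Pi n=0$ and $0\le\Pi\le B$. Since $F'=(I-\omega^{-1}c\otimes n)F$, we have
\[
B'=\frac\omega\alpha\,v\otimes v+\omega\Pi,\qquad v=Bn-\frac\alpha\omega c,\qquad v\cdot n=\frac\alpha\omega.
\]
Thus $B'n=v$, and $T'n=Tn$ is equivalent to
\begin{equation}\label{omega}
\frac\alpha\omega-P(\omega\rho)=n\cdot Tn,\qquad c=-n+\frac\omega\alpha(Bn-s).
\end{equation}
The left side of the first equation decreases strictly from $+\infty$ to $-\infty$ as $\omega$ runs through $(0,\infty)$. So $\omega$ and $c$ are unique and continuous.
\end{proof}

A \emph{step} with parameters $(n,\theta)$, $\theta>0$, sends $z$ to
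\[
z^+=z+\theta\,(z-\pi_n(z)),
\]
provided that $z^+\in Z$. A \emph{path} is a sequence $z=z_0,\dots,z_N$, $N\ge0$, in which $z_{j+1}$ is obtained from $z_j=(G_j,T_j)$ by a step $(n_j,\theta_j)$. Its \emph{leaves} are the points $X_j=\pi_{n_j}(z_j)\in\K$ for $0\le j<N$. With $\tau_j=\prod_{i<j}(1+\theta_i)^{-1}$, we have the convex combination
\begin{equation}\label{bary}
z=\sum_{j<N}(\tau_j-\tau_{j+1})X_j+\tau_Nz_N.
\end{equation}
Paths are \emph{stable}: by Lemma \ref{proj}, the same parameters define a path from every point near $z$, and this path and its leaves depend continuously on the point.

\begin{remk}\label{noTN}
A $T_N$-configuration corresponds to a path with $N\ge1$ and $z_N=z_0$. For $W=\frac12|F|^2$ in class (I), every such path is constant. Indeed, write the stress of $X_i$ as $F_i'F_i'^T-p_iI$. Each $z_j$ is an average $\langle\cdot\rangle_j$ of all the leaves with positive weights. Also $F_j=\langle F'\rangle_j$, because inversion is affine on rank-one lines in $SL(d)$. Since $X_j$ and $z_j$ have the same $n_j\cdot Tn_j$ and the same $F^Tn_j$,
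\[
p_j=\langle p\rangle_j-\big\langle|(F'-F_j)^Tn_j|^2\big\rangle_j.
\]
Taking the largest $p_j$ shows that all $p_i$ agree, so the last term vanishes for every $j$. Then $a=0$ solves \eqref{aI} at every step, and all the leaves coincide.
\end{remk}

The following notion replaces closed configurations.

\begin{defn}
An open set $\V\subset Z$ is \emph{recurrent} if there are constants $L,C_0,\delta>0$ and $0<\vartheta<1$ with the following properties. We have $\V\subset Z_L$, and from every $z\in\V$ there is a path ending in $\V$, called a \emph{returning path}, such that
\begin{itemize}
\item[\bf (R1)] $\tau_N\le\vartheta$ and $|G_N-G|>\delta$;
\item[\bf (R2)] $X\in Z_L$ and $|X|^{1/2}\le|z|^{1/2}+C_0$ for $X=X_0,\dots,X_{N-1},z_N$.
\end{itemize}
\end{defn}

\begin{thm}\label{rec}
Let $W$ be of class {\rm(I)} or {\rm(C)} and let $\mathcal C\subset Z$ be compact. There exist $T_*\in\Sy$ and a recurrent set $\V$ such that from every point of $\mathcal C+(0,T_*)$ there is a path ending in $\V$.
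\end{thm}

The two cases are proved in the next two sections.

\section{Recurrence for incompressible materials}

In this section $W$ is of class (I). When $d=2$, all terms containing $\kappa$ are to be omitted. The first lemma is the form of the Poynting effect that we need.

\begin{lem}\label{poynting}
Let $F$ range over a compact subset of $SL(d)$, let $t\perp n$ be unit vectors, and let $F'=(I+\beta t\otimes n)F$. For large $\beta$ there are $\Gamma\ge0$ and $\kappa\in[0,1]$, depending on $F'$, such that
\[
\hat T(F')=\Gamma\dev\big(t\otimes t+\kappa\,e\otimes e+O(\beta^{-1})\big),\qquad t\cdot\hat T(F')n=\Gamma\big(\beta^{-1}+O(\beta^{-2})\big),
\]
where $e=t\times n$.
\end{lem}

\begin{proof}
Let $b=FF^T$, $b'=F'F'^T$, $\alpha=n\cdot bn$ and $y=bn+\alpha\beta t$. Then
\[
b'=\alpha^{-1}y\otimes y+O(1),\qquad (b')^{-1}=\beta^2(t\cdot b^{-1}t)\,n\otimes n+O(\beta).
\]
As $\det b'=1$, the eigenvalues $l_1^2>\dots>l_d^2$ of $b'$ are simple. The corresponding unit eigenvectors satisfy $v_1=y/|y|+O(\beta^{-2})$ and $v_d=n+O(\beta^{-1})$. Hence
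\[
v_1=t+O(\beta^{-1}),\qquad v_1\cdot n=\beta^{-1}+O(\beta^{-2}),
\]
and $v_2=\pm e+O(\beta^{-1})$ if $d=3$.

Let $\hat T_i$ be the eigenvalue of $\hat T(F')$ on $v_i$. The inequalities of {\sc Baker \& Ericksen} \cite{BE} state that $\hat T_1\ge\dots\ge\hat T_d$; we recall their proof. For $i<j$, let $l^2=l_il_j$ and $F_\gamma=(I+\gamma e_1\otimes e_2)\diag(l,l,l^{-2})$, omitting the last entry if $d=2$. The function $\gamma\mapsto W(F_\gamma)$ is even and convex. For some $\gamma>0$ the matrix $F_\gamma$ has the same singular values as $F'$, and there
\[
0\le\frac{d}{d\gamma}W(F_\gamma)=e_1\cdot\hat T(F_\gamma)e_2=\frac{\hat T_i-\hat T_j}{l_i^2-l_j^2}\,\gamma l^2.
\]

It follows that $\hat T(F')=\Gamma\dev(v_1\otimes v_1+\kappa\,v_2\otimes v_2)$ with $\Gamma=\hat T_1-\hat T_d$ and $\kappa\in[0,1]$. The estimates for the $v_i$ give both formulas.
\end{proof}

Given a large number $m$, we write $\sigma=m^{-1}\dev T$.

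\begin{lem}\label{stepI}
Let $\gamma\ne0$, and let $(G,\sigma)$ range over a compact set on which $\sigma$ has simple eigenvalues. Let $e_1,\dots,e_d$ be an orthonormal eigenbasis of $\sigma$, let $i\ne j$, and let $l$ be the remaining index. For every small $\phi>0$ and all $m\ge m_0(\phi)$ there is a step with
\begin{align*}
G^+&=G(I+\gamma e_j\otimes e_i)+O(\phi),\\
\sigma^+&=\sigma-\lambda\dev(e_j\otimes e_j+\kappa\,e_l\otimes e_l)+O(\phi^2),
\end{align*}
where $\lambda\asymp\phi$ and $\kappa\in[0,1]$. The implied constants are independent of $\phi$ and $m$.
\end{lem}

\begin{proof}
For a unit vector $\zeta\perp e_i$, put $n=\cos\phi\,e_i+\sin\phi\,\zeta$. If $\sigma e_i=\sigma_ie_i$, then
\[
s=m\phi\big((\sigma-\sigma_iI)\zeta+O(\phi)\big),\qquad |s|\asymp m\phi.
\]
Write the solution of \eqref{aI} as $a=\beta t$ with $\beta=|a|$. Since $\hat T$ is continuous, $\beta\to\infty$ uniformly as $m\to\infty$, and we may assume $\beta^{-1}\le\phi^2$. Lemma \ref{poynting} gives $|s|\le C\Gamma/\beta$ and $t\cdot s\ge\Gamma/(2\beta)$. Therefore
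\[
t\cdot s\asymp|s|\asymp\Gamma/\beta.
\]
In particular, $Q_{e_i}t\cdot(\sigma-\sigma_iI)\zeta>0$ for small $\phi$.

On the unit sphere of $e_i^\perp$, the continuous map $\zeta\mapsto Q_{e_i}t/|Q_{e_i}t|$ is thus homotopic to the homeomorphism $\zeta\mapsto(\sigma-\sigma_iI)\zeta/|(\sigma-\sigma_iI)\zeta|$. When $d=2$ the two maps are equal. In either case the first map is onto. Since $t\cdot e_i=O(\phi)$, we can choose $\zeta$ so that $t=(\operatorname{sgn}\gamma)e_j+O(\phi)$.

Take $\theta=|\gamma|/\beta$. Then
\[
G^+=G(I+|\gamma|\,t\otimes n),\qquad \sigma^+=(1+\theta)\sigma-\theta m^{-1}\hat T(F').
\]
Lemma \ref{poynting} gives the assertion with $\lambda=|\gamma|\Gamma/(\beta m)\asymp\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rec} in case {\rm(I)}]
Let $\sigma_*=\diag(-1,0,1)$, or $\sigma_*=\diag(-1,1)$ if $d=2$. Let $\ell(\sigma)\in\R^d$ be the vector of ordered eigenvalues of $\sigma$ minus that of $\sigma_*$. Fix $R>2$ with $|G|<R$ on $\mathcal C$, and set
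\[
\V_m=\{z\in Z:|G|<R,\ |\ell(\sigma)|<1/4\},\qquad T_*=m\sigma_*.
\]
For large $m$ we have $\mathcal C+(0,T_*)\subset\V_m$.

We claim that, for large $m$, there is a path from each $z\in\overline{\V_m}$ into $\V_m$ with $|G_N-G|>1$. Otherwise there are counterexamples $z^k$ with $m_k\to\infty$ and $(G^k,\sigma^k)\to(G,\sigma)$. The eigenvalues of $\sigma$ are simple.

Suppose first that $|\ell(\sigma)|=1/4$. Let $\ell_j$ be the largest entry of $\ell(\sigma)$ and $\ell_i$ the smallest. The entries sum to zero, so
\[
\ell_j+\kappa\ell_l\ge\min\{\ell_j,-\ell_i\}>0\qquad\forall\,\kappa\in[0,1].
\]
Apply Lemma \ref{stepI} to $z^k$ with these indices and $\gamma=1$. As $k\to\infty$,
\[
|\ell(\sigma^{k+})|^2\le\tfrac1{16}-2\lambda\min\{\ell_j,-\ell_i\}+O(\phi^2)+o(1).
\]
Fix a small $\phi$. Along a subsequence the new pairs converge to some $(\tilde G,\tilde\sigma)$ with $|\ell(\tilde\sigma)|<1/4$. If $|\ell(\sigma)|<1/4$ from the start, we omit this step and put $(\tilde G,\tilde\sigma)=(G,\sigma)$.

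Since $SO(d)$ has diameter $2\sqrt2$, there is a rotation $G_*$ with $|G_*-G|>1$. Write $\tilde G^{-1}G_*$ as a finite product of shears $I+\gamma e_j\otimes e_i$ in an eigenbasis of $\tilde\sigma$. Apply Lemma \ref{stepI} once for each factor, with a new small $\phi$. Each step changes the normalized stress, and hence its eigenbasis, by $O(\phi)$. The final pair is therefore $(G_*,\tilde\sigma)+O(\phi)+o(1)$. For small $\phi$ and large $k$ this contradicts the choice of $z^k$, and the claim follows.

Now fix $m$. Steps commute with the translations $T\mapsto T+qI$, and $\overline{\V_m}$ is compact modulo these translations. By stability, finitely many lists of parameters suffice in the claim, each used on a set that is compact modulo translations. All these lists have $N\ge1$, which gives (R1). The distances from $z$ to the leaves and to $z_N$ are uniformly bounded. Since $\det G=1$ on $Z$, this gives (R2).
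\end{proof}

\section{Recurrence for compressible neo-Hookean materials}

In this section $W$ is of class (C), and we set $\Sigma=T+P(\rho)I$. By the proof of Lemma \ref{proj}, a step is given by
\begin{equation}\label{stepC}
\begin{gathered}
G^+=G(I-\theta c\otimes n),\qquad \rho^+=\rho\,\big(1+\theta(1-\omega)\big),\\
T^+=T+\theta\big(Q_nTQ_n+P(\omega\rho)Q_n-Y\big),\qquad Y=\frac\omega\alpha\,s\otimes s+\omega\Pi.
\end{gathered}
\end{equation}
The equation for $\omega$ in \eqref{omega} can be written as
\begin{equation}\label{omega2}
P(\omega\rho)-\alpha/\omega=P(\rho)-n\cdot\Sigma n.
\end{equation}
In particular, if $n\cdot\Sigma n\ge\alpha$, then $\omega\le1$ and $\rho^+\ge\rho$.

We shall work with sequences of states $z^k$ and numbers $m_k>0$, usually suppressing $k$, such that
\begin{equation}\label{regime}
\rho\to\infty,\qquad B/m\to0,\qquad \Sigma/m\to\sigma,\qquad m/P(\rho)\to\iota\in\{0,1\}.
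\end{equation}
After division by $P(\rho)$, the left side of \eqref{omega2} is increasing in $\omega$ and tends to $\omega^r$ for each fixed $\omega$. Consequently
\begin{equation}\label{limomega}
\omega\to(1-\iota\,n\cdot\sigma n)^{1/r}\qquad\text{if }\iota\,n\cdot\sigma n<1.
\end{equation}
When $\iota=0$, this holds uniformly in $n$. We call a matrix \emph{scalar} if it is a multiple of $I$.

\begin{lem}\label{shear}
Assume \eqref{regime}, with $\sigma$ not scalar and $\iota\sigma\le I$. Let $A\in SL(d)$ and $0<\sigma'\le\sigma$. There are pairs $(\tilde A,\tilde\sigma)\in SL(d)\times\Sy$, arbitrarily close to $(A,\sigma')$, with the following property. For large $k$ there are paths from $z^k$, of a fixed length $N$, such that
\[
G^{-1}G_N\to\tilde A,\qquad \Sigma_N/m\to\tilde\sigma.
\]
Along these paths $\rho$ does not decrease, each $G^{-1}G_j$ has a limit in $SL(d)$, each $(T_j-T)/m$ has a limit, and each $\omega_j$ has a positive limit.
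\end{lem}

\begin{proof}
\emph{The limit of one step.} Fix $\gamma>0$ and $n$ with $\iota\,n\cdot\sigma n<1$. Take $\theta=\gamma\alpha/(\omega m)$, which tends to $0$, and let $\hat s=Q_n\sigma n$. By \eqref{omega} and \eqref{limomega},
\[
-\theta c\to\gamma\hat s,\qquad \theta Y/m\to\gamma\,\hat s\otimes\hat s.
\]
By \eqref{omega2}, $P(\omega\rho)-P(\rho)=O(m)$, and so $Q_nTQ_n+P(\omega\rho)Q_n=O(m)$. Since $\rho^+-\rho=\theta(\rho-\omega\rho)$, the mean value theorem and \eqref{P} give $P(\rho^+)-P(\rho)=O(\theta m)$. Hence the new states again satisfy \eqref{regime}, with $\sigma-\gamma\hat s\otimes\hat s$ in place of $\sigma$.

On the limits $(A_0,\sigma_0)$ of $(G^{-1}G_j,\Sigma_j/m)$, such a step therefore acts by the continuous map
\begin{equation}\label{move}
(A_0,\sigma_0)\mapsto\big(A_0(I+\gamma\hat s\otimes n),\ \sigma_0-\gamma\hat s\otimes\hat s\big),\qquad \hat s=Q_n\sigma_0n.
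\end{equation}

\emph{The reachable pairs.} Let $\mathcal A$ be the closure of the set reached from $(I,\sigma)$ by finitely many moves \eqref{move}, with arbitrary $n$ and $\gamma>0$. It is invariant under these moves. Let $(A_0,\sigma_0)\in\mathcal A$ with $\sigma_0$ not scalar.

Let $e,e'$ be unit eigenvectors of $\sigma_0$ with eigenvalues $\lambda\ne\lambda'$. For $n=\cos\phi\,e+\sin\phi\,e'$ we have
\[
\hat s=(\lambda'-\lambda)\sin\phi\cos\phi\,(\cos\phi\,e'-\sin\phi\,e).
\]
Given $\beta\ne0$, choose the sign of $\phi$ and $\gamma>0$ so that $\gamma(\lambda'-\lambda)\sin\phi\cos\phi=\beta$. Letting $\phi\to0$ gives $(A_0(I+\beta e'\otimes e),\sigma_0)\in\mathcal A$. These shears generate $SL(d)$; if $\sigma_0$ has a double eigenvalue, the missing elementary shears are commutators of the available ones. Thus
\begin{equation}\label{fiber}
SL(d)\times\{\sigma_0\}\subset\mathcal A.
\end{equation}

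Next, let $t$ be a unit vector that is not an eigenvector of $\sigma_0$. Some unit eigenvector $n\in t^\perp$ of $Q_t\sigma_0Q_t$ has $t\cdot\sigma_0n\ne0$, and then $\hat s=(t\cdot\sigma_0n)t$. So one move replaces $\sigma_0$ by $\sigma_0-\beta t\otimes t$, for any $\beta>0$. The new matrix is not scalar, since $t$ is not an eigenvector of it.

Write $\sigma-\sigma'=\sum_i\beta_it_i\otimes t_i$ with $\beta_i>0$. The non-eigenvectors of a non-scalar matrix are dense, so we can subtract these terms in turn after arbitrarily small changes of the $t_i$. Together with \eqref{fiber}, this shows that $(A,\sigma')\in\mathcal A$.

\emph{Conclusion.} Choose moves that reach a pair $(\tilde A,\tilde\sigma)$ near $(A,\sigma')$ with $\tilde\sigma>0$, and discard those with $\hat s=0$. The intermediate matrices satisfy $\tilde\sigma\le\sigma_j\le\sigma$. We have $\iota\,n_j\cdot\sigma_jn_j<1$, because equality would make $n_j$ an eigenvector of $\sigma_j$. The first part of the proof thus applies to every move. Finally, $n_j\cdot\sigma_jn_j>0$ gives $\omega_j\le1$ for large $k$.
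\end{proof}

Let $\sigma_*=\diag(1,\dots,d)$, $\nu=r-1+2/d$ and $\bar B=\rho^{2/d-1}B$; note that $\det\bar B=1$. For $\epsilon,\mu>0$, define the open set
\[
\V_{\epsilon,\mu}=\Big\{z\in Z:\ \Big\|\frac{\Sigma}{\mu\rho^{1-2/d}}-\sigma_*\Big\|<\frac14,\quad \|\bar B\|<\epsilon\mu,\quad \mu<\epsilon\rho^\nu\Big\}.
\]

\begin{lem}\label{cycle}
There is $\epsilon\in(0,1)$ such that $\bigcup_{2/\epsilon\le\mu\le R}\V_{\epsilon,\mu}$ is recurrent for every $R\ge2/\epsilon$.
\end{lem}

\begin{proof}
Put $m=\mu\rho^{1-2/d}$. We claim that for some $\epsilon$ and all $\mu\ge2/\epsilon$, there is a path from each $z\in\V_{\epsilon,\mu}$ into $\V_{\epsilon,\mu}$ such that
\begin{equation}\label{claim}
\begin{gathered}
\tau_N\le1/2,\qquad \|G^{-1}G_N-I\|>1/2,\\
|G^{-1}G_j|,\ \ |G_j^{-1}G|,\ \ |T_j-T|/m,\ \ \omega_j^{\pm1}\ \le\ 1/\epsilon\qquad\forall\,j.
\end{gathered}
\end{equation}
Otherwise take counterexamples with $\epsilon_k\to0$. They satisfy $\|B\|<\epsilon m$, $m<\epsilon\rho^r$ and $\rho^\nu>2/\epsilon^2$. So a subsequence satisfies \eqref{regime} with $\iota=0$ and $\|\sigma-\sigma_*\|\le1/4$.

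For the first step, take $\theta=1$ and a unit eigenvector $n$ of $T-B$. Then $s=Q_nBn$ and $c=(\omega-1)n$. We have $\omega\le1$ and $\omega\to1$, so $G^{-1}G^+\to I$ and the leaf has $B'=o(m)$. Moreover,
\[
\Sigma^+=2\Sigma-B'+\big[P((2-\omega)\rho)+P(\omega\rho)-2P(\rho)\big]I.
\]
By \eqref{P}, the bracket is $o(P(\rho)-P(\omega\rho))$, which is $o(m)$ by \eqref{omega2}. Hence $\Sigma^+/m\to2\sigma$. The matrix $2\sigma$ is not scalar, and $2\sigma\ge\sigma_*$.

Using the initial state, choose $t\in[0,1]$ with $\|\bar B\|^t=\min\{2,\|\bar B\|\}$. Let $A_k=\bar B^{t/2}R_0$, where $R_0$ is a fixed rotation with eigenvalue $-1$. The $A_k$ are bounded in $SL(d)$, so we may assume $A_k\to A$. They satisfy
\begin{equation}\label{Ak}
\|A_k-I\|\ge1,\qquad \|A_k^{-1}\bar BA_k^{-T}\|=\max\{1,\|\bar B\|/2\}\le\epsilon\mu/2.
\end{equation}

Continue the path by Lemma \ref{shear} with target $(A,\sigma_*)$. Then $\rho_N\ge\rho$ and $\rho_N/\rho\to1$. With $E=G^{-1}G_N$ we have $\bar B_N=(\det E)^{2/d}E^{-1}\bar BE^{-T}$, and $E^{-1}A_k\to\tilde A^{-1}A$. If $(\tilde A,\tilde\sigma)$ is close enough to $(A,\sigma_*)$, then \eqref{Ak} shows that $z_N\in\V_{\epsilon,\mu}$ and that \eqref{claim} holds for large $k$. This contradiction proves the claim.

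Now let $\mu\le R$, and allow constants to depend on $\epsilon$ and $R$. Then $\rho\ge1$ and $\bar B^{\pm1}$ are bounded. By \eqref{claim},
\[
|G_j^{\pm1}|\le C\rho^{\pm1/d},\qquad \alpha_j\asymp|B_j|\asymp m\asymp\rho^{1-2/d},\qquad |\dev T_j|\le Cm.
\]
By \eqref{omega}, the matrices $(I+c_j\otimes n_j)^{\pm1}$ are bounded, and the stress of $X_j$ differs from $T_j$ by
\[
Y_j-(\alpha_j/\omega_j)Q_{n_j}-Q_{n_j}\big(T_j-(n_j\cdot T_jn_j)I\big)Q_{n_j}=O(m).
\]
So $z$ and the points $X$ in (R2) lie in a fixed $Z_L$, and $|X-z|\le C\rho^{1/2}$. Also $\rho\le C|z|$, because $|T|\ge P(\rho)-Cm$ and $|G|\ge1$. Thus $|X|\le|z|+C|z|^{1/2}$, which gives (R2). Property (R1) follows from \eqref{claim} with $\delta=1/(2L)$.
\end{proof}

It remains to reach these highly compressed states from arbitrary data.

\begin{lem}\label{entry}
There are diagonal matrices $T_*^k$ with the following property. From any points $z^k\in\mathcal C+(0,T_*^k)$ there are, for large $k$, paths whose endpoints satisfy \eqref{regime} with $m=P(\rho)$ and $\sigma=I-\frac12Q_{e_d}$.
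\end{lem}

\begin{proof}
Consider a sequence of steps with $|B|+|s|=O(\rho)$, $\alpha\asymp\rho$, $\omega\to0$ and $\theta\to\infty$. Then $F$ is bounded, $c\to-n$ and $Y=o(\rho)$. Hence \eqref{stepC} gives
\begin{equation}\label{compress}
\begin{gathered}
\rho^+\sim\theta\rho,\qquad F^+=Q_nF+o(1),\\
T^+=T+\theta\big(Q_nTQ_n+P(\omega\rho)Q_n+o(\rho)\big).
\end{gathered}
\end{equation}
This applies to a first step from $z^k$ with $\theta\to\infty$ whenever $n$ is a coordinate vector with $n\cdot T_*^kn=k$. Indeed, then $s=O(1)$, and \eqref{omega} gives $\omega\to0$ and
\begin{equation}\label{first}
0\le-P(\omega\rho)\le k+O(1).
\end{equation}

\emph{The case $r>1$.} Take $T_*^k=k(e_d\otimes e_d-Q_{e_d})$ and $n=e_d$, and put $H=k-P(\omega\rho)\ge k$. We have $P(\rho^+)<2\theta H$ at $\theta=1$ if $k$ is large. Since $r>1$, the reverse inequality holds as $\theta\to\infty$. Choose $\theta\ge1$ with $P(\rho^+)=2\theta H$; then $\theta\to\infty$ as $k\to\infty$. By \eqref{compress},
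\[
T^+=-\theta HQ_{e_d}+O(k+\theta),\qquad B^+=O(\rho^+)=o(P(\rho^+)).
\]
Thus $T^+/P(\rho^+)\to-\frac12Q_{e_d}$, as required.

\emph{The case $r=1$.} Put $\Theta=k^{3(d-1)}$, define $J_k\to\infty$ by $h'(J_k)=\Theta$, and let $M=\Theta J_k$. Take $T_*^k=\diag(k,k^2,M)$, or $T_*^k=\diag(k,M)$ if $d=2$. Denote the initial values of $\rho$ and $F$ by $\rho_0$ and $F_0$. We perform the steps $(e_1,\theta),\dots,(e_{d-1},\theta)$ with $\theta^{d-1}=\lambda\Theta$. The estimates below are uniform for $\lambda$ in compact subsets of $(0,\infty)$, where $\theta\asymp k^3$.

By \eqref{compress} and \eqref{first}, after the first step we have $\rho\sim\theta\rho_0$ and
\[
T_{11}=O(k),\qquad T_{1j}=O(1)\ \ (j>1),\qquad T_{dd}\sim\theta M.
\]
If $d=3$, we also have $T_{22}\sim\theta k^2$ and $T_{23}=O(\theta)$. In the second step, therefore, $\alpha\asymp\rho$ and $|B|+|s|=O(\rho)$. Testing \eqref{omega} with fixed multiples of $k^{-2}$ shows that $\omega\asymp k^{-2}$. Hence $P(\omega\rho)=O(k)=o(\rho)$, and \eqref{compress} applies again. In both dimensions we arrive at a state, depending continuously on $\lambda$, with
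\begin{gather*}
\rho\sim\lambda\Theta\rho_0,\qquad F=(e_d\otimes e_d)F_0+o(1),\\
T=T_{dd}\,e_d\otimes e_d+o(\rho),\qquad T_{dd}\sim\lambda\Theta^2J_k.
\end{gather*}

The last step has $n=e_d$. By \eqref{omega}, the number $J=1/(\omega\rho)$ solves
\[
\alpha\rho J+h'(J)=T_{dd}.
\]
The left side increases with $J$. At $J=J_k$, its ratio to the right side is $\lambda\rho_0^2|F_0^Te_d|^2+o(1)$. Also $P(\rho)\sim h_0\lambda\Theta\rho_0$. For a small fixed $\lambda$, depending only on $\mathcal C$ and $h_0$, it follows that $h'(J)>\Theta>P(\rho)/2$ for large $k$. For a large fixed $\lambda$, both inequalities are reversed. We choose an intermediate $\lambda$ such that
\[
-P(\omega\rho)=h'(J)=P(\rho)/2.
\]
Then $J\to\infty$ and $\omega\to0$. Take the last parameter $\theta'\to\infty$ so large that $T_{dd}=o(\theta'\rho)$. Since $P(\rho^+)\sim\theta'P(\rho)$, \eqref{compress} gives $T^+/P(\rho^+)\to-\frac12Q_{e_d}$. It also gives $F^+\to0$, so $B^+=o(P(\rho^+))$.
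\end{proof}

\begin{proof}[Proof of Theorem \ref{rec} in case {\rm(C)}]
Take $\epsilon$ from Lemma \ref{cycle} and fix $0<\epsilon'<\min\{1/6,\ \epsilon r/h_0\}$. Given any $z^k\in\mathcal C+(0,T_*^k)$, follow the paths of Lemma \ref{entry}. Continue them by Lemma \ref{shear} with $\iota=1$, $A=I$ and $\sigma'=\epsilon'\sigma_*$, requiring $\|\tilde\sigma-\sigma'\|<\epsilon'/4$. For large $k$ the endpoint lies in $\V_{\epsilon,\mu}$, where
\[
\mu=\epsilon'P(\rho_N)\rho_N^{2/d-1}\to\infty.
\]
The sequence $z^k$ was arbitrary. So for some $k$ there is a path from every point of $\mathcal C+(0,T_*^k)$ into some $\V_{\epsilon,\mu}$ with $\mu\ge2/\epsilon$. By stability and compactness, finitely many values of $\mu$ suffice. Lemma \ref{cycle} completes the proof.
\end{proof}

\section{Localized waves and a symmetric antidivergence operator}

From now on the two classes are treated together. A \emph{perturbation} in a bounded open set $U\subset\R^d$ is a pair $(\Phi,E)$ of the following kind. The map $\Phi$ is a smooth diffeomorphism of $\R^d$ that equals the identity outside a compact subset of $U$, with $\det D\Phi=1$ in case (I). The field $E\in C_c^\infty(U;\Sy)$ satisfies $\dv E=0$. Note that $\Phi(U)=U$ and $\int E=0$.

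\begin{lem}\label{wave}
Let $z',z''\in Z$ with $z''-z'\in\Lambda_n$, and let $(G,T)=(1-\lambda)z'+\lambda z''$ with $0<\lambda<1$. For every $\epsilon>0$ there is a perturbation in $U$ such that $\zeta=(GD\Phi,T+E)$ satisfies
\begin{itemize}
\item[(a)] $\dist(\zeta,[z',z''])<\epsilon$ everywhere;
\item[(b)] $\zeta=z'$ and $\zeta=z''$ on disjoint open subsets of $U$ whose measures exceed $(1-\epsilon)(1-\lambda)|U|$ and $(1-\epsilon)\lambda|U|$, respectively.
\end{itemize}
\end{lem}

\begin{proof}
Write $z''-z'=(G\xi\otimes n,\sum_i\beta_it_i\otimes t_i)$ with $t_i\perp n$. Choose a smooth $1$-periodic function $H$ with $-\lambda\le H''\le1-\lambda$, where the two extreme values are taken on intervals of lengths close to $1-\lambda$ and $\lambda$. Choose $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ on an open set of nearly full measure. For large $k$, let $\psi(y)=k^{-2}\chi(y)H(ky\cdot n)$. Then
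\[
D^2\psi=\chi H''\,n\otimes n+O(1/k).
\]

Put $t\wedge n=t\otimes n-n\otimes t$ and
\[
E=\sum_i\beta_i\,(t_i\wedge n)\,D^2\psi\,(t_i\wedge n)^T.
\]
This field is symmetric, and it is divergence-free because $t_i\wedge n$ is skew. It equals $\chi H''\sum_i\beta_it_i\otimes t_i+O(1/k)$.

In case (C), let $\Phi(y)=y+(n\cdot\nabla\psi)\,\xi$. Then
\begin{equation}\label{DPhi}
D\Phi=I+\chi H''\,\xi\otimes n+O(1/k).
\end{equation}
For large $k$ the determinant is positive, so $\Phi$ is a proper local diffeomorphism of $\R^d$ and hence a diffeomorphism.

In case (I) we have $\xi\perp n$. Let $\Phi$ be the time-one flow of the divergence-free field $\Xi=(\xi\wedge n)\nabla\psi$. Since $\Xi=O(1/k)$ and $\Xi\cdot n=O(1/k^2)$, both $y$ and $ky\cdot n$ change by $O(1/k)$ along a trajectory. On the trajectory from $y$, therefore,
\[
D\Xi=\chi(y)H''(ky\cdot n)\,\xi\otimes n+O(1/k).
\]
As $(\xi\otimes n)^2=0$, the linearized flow equation gives \eqref{DPhi} again.

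This proves (a). For large $k$, all error terms vanish on any given compact subset of the interior of $\{\chi=1\}$, which proves (b).
\end{proof}

The body force is handled by the following operator. For $g\in L^\infty(\Omega^*;\R^d)$, extended by zero, let $v$ be its Newtonian potential, so that $\Delta v=g$. Set
\[
\mathcal Rg=Dv+Dv^T-(\dv v)I.
\]

\begin{lem}\label{anti}
We have $\mathcal Rg\in C(\overline{\Omega^*};\Sy)$ and $\dv\mathcal Rg=g$. If $g_j\to0$ weakly* in $L^\infty$, then $\mathcal Rg_j\to0$ uniformly on $\overline{\Omega^*}$.
\end{lem}

\begin{proof}
The identity follows by differentiation. The kernel of $\mathcal R$ is locally integrable, which gives pointwise convergence. The operator is bounded from $L^\infty$ to $C^{1/2}(\overline{\Omega^*})$, so the convergence is uniform.
\end{proof}

\section{Convex integration and the improvement of subsolutions}

Fix a recurrent set $\V$ with constants $L,C_0,\delta,\vartheta$; clearly $L$ may be increased. Call a path \emph{good} if it ends in $\V$ and its leaves lie in $Z_L$. Let $\U$ be the set of starting points of good paths.

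Choose $\beta_0>0$ with $e^{\beta_0C_0}(1+\vartheta)\le2$, and let $\Psi(z)=\exp(\beta_0|z|^{1/2})$. The \emph{cost} of a good path is
\[
\sum_{j<N}(\tau_j-\tau_{j+1})\Psi(X_j)+2\tau_N\Psi(z_N).
\]
For $z\in\U$, let $V(z)$ be the infimum of the costs of good paths from $z$. We also put $d_\K=\min\{1,\dist(\cdot,\K)\}$. The following properties hold.

\begin{itemize}
\item[\bf (U1)] The set $\U$ is open and $V$ is upper semicontinuous, by stability. In particular, $V$ is bounded on compact subsets of $\U$.
\item[\bf (U2)] We have $\U\subset Z_L$, since inversion maps rank-one segments in $GL^+(d)$ onto segments. By \eqref{bary} and Jensen's inequality, $|z|^q\le C_qV(z)$ for $1\le q<\infty$.
\item[\bf (U3)] Appending a returning path to a good path does not increase the cost. Indeed, a returning path from $z$ costs at most $e^{\beta_0C_0}(1+\vartheta)\Psi(z)\le2\Psi(z)$.
\item[\bf (U4)] For a good path and $0<\eta\le1$, the point $X_j^\eta=(1-\eta)X_j+\eta z_{j+1}$ lies in $\U$, and
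\[
V(X_j^\eta)\le(1-\eta)\Psi(X_j)+\eta V(z_{j+1}).
\]
Indeed, $\pi_{n_j}(X_j^\eta)=X_j$, so for $\eta<1$ the step $(n_j,\eta^{-1}-1)$ leads from $X_j^\eta$ to $z_{j+1}$.
\end{itemize}

\begin{lem}\label{model}
Let $z=(G,T)\in\U$ and $\epsilon>0$. There is a perturbation in $\square=(0,1)^d$ such that $\zeta=(GD\Phi,T+E)$ has values in $\U$,
\[
\int_\square V(\zeta)<V(z)+\epsilon,\qquad \int_\square d_\K(\zeta)<\epsilon,
\]
and the first component of $\zeta$ takes two values at distance greater than $\delta$.
\end{lem}

\begin{proof}
Take a good path from $z$ of cost less than $V(z)+\epsilon$. Append at least one returning path, and enough of them to make $\tau_N<\epsilon$. By (U3) the bound on the cost persists.

For small $\eta$, each $z_j$ lies between $X_j^\eta$ and $z_{j+1}$. Splitting $z_0,z_1,\dots$ in turn along these segments gives a probability measure $\mu_\eta$ carried by $X_0^\eta,\dots,X_{N-1}^\eta,z_N$. As $\eta\to0$, its weights tend to those in \eqref{bary}. By (U4) and the inequality $V(z_N)\le2\Psi(z_N)$, we can fix $\eta$ so that
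\[
\int V\,d\mu_\eta<V(z)+\epsilon,\qquad \int d_\K\,d\mu_\eta<\epsilon.
\]
The segments $[X_j^\eta,z_{j+1}]$ lie in $\U$, so their union has a compact neighborhood $\mathcal N\subset\U$.

Apply Lemma \ref{wave} to these segments for $j=0,\dots,N-1$, each time in the open set where the previous application produced the value $z_j$. Compose each new diffeomorphism on the right, and add the stress fields. The resulting $\zeta$ has values in $\mathcal N$, and its distribution is as close to $\mu_\eta$ in total variation as we wish. Since $V$ is bounded on $\mathcal N$, both integral estimates follow.

All the perturbations have compact support, so $\zeta$ attains every value $z_j$. The last assertion now follows from (R1).
\end{proof}

Let $\bar w=\bar u^{-1}$. A \emph{subsolution} is a pair $(w,T)$ such that $w=\bar w\circ\Phi$ for some perturbation $(\Phi,0)$ in $\Omega^*$, $T\in C(\overline{\Omega^*};\Sy)$, and
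\[
\dv T+g_w=0\ \text{ in }\Omega^*,\qquad z:=(Dw,T)\in\U\ \text{ on }\overline{\Omega^*}.
\]

\begin{thm}\label{improve}
Let $(w,T)$ be a subsolution, $U\subset\Omega^*$ a nonempty open set and $\epsilon>0$. There are subsolutions $(w_j,T_j)$, with $z_j=(Dw_j,T_j)$, such that
\begin{itemize}
\item[(a)] $w_j\to w$ and $w_j^{-1}\to w^{-1}$ uniformly, and $z_j\to z$ weakly* in $L^\infty$;
\item[(b)] $\int_{\Omega^*}V(z_j)<\int_{\Omega^*}V(z)+\epsilon$ and $\int_{\Omega^*}d_\K(z_j)<\epsilon$;
\item[(c)] for each $j$, there are two balls in $U$ on which the averages of $Dw_j$ differ by more than $\delta$.
\end{itemize}
\end{thm}

\begin{proof}
Let $0<\epsilon'<|U|$. For $y\in\Omega^*$, apply Lemma \ref{model} to $z(y)$ and $\epsilon'$ to obtain $(\Phi_y,E_y)$ and $\zeta_y$. By (U1) and Fatou's lemma, there is $\eta_y>0$ such that the conclusions of Lemma \ref{model} hold for every continuous $Z$-valued function on $\bar\square$ within uniform distance $2\eta_y$ of $\zeta_y$.

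Suppose that $y$ is a Lebesgue point of the bounded function $V(z)$. Every sufficiently small closed cube $\square_y\subset\Omega^*$ centered at $y$ satisfies
\begin{gather*}
V(z(y))<\frac1{|\square_y|}\int_{\square_y}V(z)+\epsilon',\\
\big|\big(Dw(y')D\Phi_y,\ T(y'')+E_y\big)-\zeta_y\big|<\eta_y\quad\text{on }\bar\square\qquad\forall\,y',y''\in\square_y.
\end{gather*}
By Vitali's theorem, finitely many disjoint cubes of this kind cover $\Omega^*$ up to a set of measure less than $\epsilon'$.

Divide each selected cube $\square_y$ into $j^d$ equal cubes $y_0+l\square$. On each of these, set
\[
\Phi_j(y_0+lx)=y_0+l\Phi_y(x),\qquad E_j(y_0+lx)=E_y(x).
\]
Elsewhere, let $\Phi_j$ be the identity and $E_j=0$. Define
\[
w_j=w\circ\Phi_j,\qquad T_j=T+E_j+\mathcal R(g_w-g_{w_j}).
\]
Then $\dv T_j+g_{w_j}=0$. The maps $\Phi_j^{\pm1}$ tend uniformly to the identity, $D\Phi_j$ is bounded, and $E_j\to0$ weakly*. For continuous $\phi$ we have
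\begin{equation}\label{force}
\int_{\Omega^*}g_{w_j}\cdot\phi\,dy=\int_\Omega f\cdot\phi(w_j^{-1})\,dx,
\end{equation}
so $g_{w_j}\to g_w$ weakly*. By Lemma \ref{anti}, the last term in $T_j$ tends uniformly to zero. This proves (a).

Let $j$ be large. On each small cube, the rescaled function $z_j$ is within $2\eta_y$ of $\zeta_y$. Outside the selected cubes, $z_j\to z$ uniformly. Thus $(w_j,T_j)$ is a subsolution, and (U1) gives
\[
\limsup_{j\to\infty}\int_{\Omega^*}V(z_j)\le\int_{\Omega^*}V(z)+2\epsilon'|\Omega^*|,\qquad \int_{\Omega^*}d_\K(z_j)\le\epsilon'(|\Omega^*|+1).
\]
This gives (b) if $\epsilon'$ is small. Since $\epsilon'<|U|$, the set $U$ contains one of the small cubes for large $j$. There the continuous function $Dw_j$ takes two values at distance greater than $\delta$, which gives (c). We finish by discarding finitely many $j$.
\end{proof}

\section{Proof of the main theorems}

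Both main theorems follow from an $h$-principle for the relation \eqref{pdr}.

\begin{thm}\label{hprinciple}
Let $(\bar w,\bar T)$ be a subsolution and $\epsilon>0$. There exist a homeomorphism $w\colon\overline{\Omega^*}\to\bar\Omega$, with inverse $u$, and a field $T\colon\Omega^*\to\Sy$ such that
\begin{itemize}
\item[(a)] $u-\bar u$, extended by zero outside $\Omega$, is $2L$-Lipschitz, and $\|u-\bar u\|_{L^\infty}<\epsilon$;
\item[(b)] $w-\bar w\in W_0^{1,q}(\Omega^*)$ and $T\in L^q(\Omega^*)$ for all $q<\infty$;
\item[(c)] $(Dw,T)\in\K$ almost everywhere, and
\begin{equation}\label{cauchy}
\int_{\Omega^*}T:D\phi\,dy=\int_\Omega f\cdot\phi(u)\,dx\qquad\forall\,\phi\in C_c^\infty(\Omega^*;\R^d);
\end{equation}
\item[(d)] the essential oscillation of $Dw$ on every nonempty open subset of $\Omega^*$ is at least $\delta$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorems \ref{mainI} and \ref{mainC}]
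We first deduce these from Theorem \ref{hprinciple}. Apply Theorem \ref{rec} to the compact set
\[
\mathcal C=\big\{\big(D\bar w(y),-\mathcal Rg_{\bar w}(y)\big):y\in\overline{\Omega^*}\big\}.
\]
By stability and compactness, we can increase $L$ so that $\mathcal C+(0,T_*)\subset\U$. Then $(\bar w,\ T_*-\mathcal Rg_{\bar w})$ is a subsolution, and $L$ does not depend on $\epsilon$. Let $w$, $u$ and $T$ be given by Theorem \ref{hprinciple}.

Continuous $W^{1,q}$ maps with $q>d$ are differentiable almost everywhere and send null sets to null sets. This applies to $u$ and $w$, so $Du(x)=Dw(u(x))^{-1}$ for almost every $x$. By the area formula,
\[
\int_\Omega\big(|Du^{-1}|+|T|\big)^q(u(x))\,dx=\int_{\Omega^*}\big(|Dw|+|T|\big)^q\det Dw\,dy<\infty,
\]
where $Du^{-1}=Dw$ is the gradient of the inverse map.

Put $S=T(u)\cof Du$. By the definition of $\K$, we have $S=DW(Du)$ in case (C), and $S=DW(Du)-p\cof Du$ for a scalar function $p$ in case (I). Part (b) of each theorem follows from the last estimate; in case (C) we also use that $|h(J)|\le CJ^{-r}$ for bounded $J$. Part (a) follows from Theorem \ref{hprinciple}(a). In case (I), $Dw$ is bounded, so $w$ is Lipschitz by Theorem \ref{hprinciple}(b).

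Given $\varphi\in C_c^\infty(\Omega;\R^d)$, the function $\phi=\varphi\circ w$ has compact support in $\Omega^*$ and lies in every $W^{1,q}$. By approximation it may be used in \eqref{cauchy}. The change of variables $y=u(x)$ then gives \eqref{weak}.

In case (I), inversion is bi-Lipschitz on bounded subsets of $SL(d)$, so Theorem \ref{hprinciple}(d) gives Theorem \ref{mainI}(c). In case (C), suppose that $u$ is $C^1$ on a nonempty open set. Then $\det Du>0$ on some ball, and $w$ is $C^1$ on the image of that ball. This contradicts Theorem \ref{hprinciple}(d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{hprinciple}]
Let $U_1,U_2,\dots$ be a base of nonempty open sets for $\Omega^*$. Start from $(w_0,T_0)=(\bar w,\bar T)$. By Theorem \ref{improve} we can choose inductively subsolutions $(w_k,T_k)$, with $u_k=w_k^{-1}$ and $z_k=(Dw_k,T_k)$, such that
\begin{gather}
\|w_{k+1}-w_k\|_{L^\infty}+\|u_{k+1}-u_k\|_{L^\infty}<2^{-k-2}\epsilon,\label{i1}\\
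\int_{\Omega^*}V(z_{k+1})<\int_{\Omega^*}V(z_k)+2^{-k},\qquad \int_{\Omega^*}d_\K(z_{k+1})<2^{-k},\label{i2}\\
|(z_{k+1}-z_k,z_i)_{L^2}|<2^{-k}\qquad\forall\,i\le k.\label{i3}
\end{gather}
At stage $k\ge1$ we also select two balls in $U_k$ on which the averages of $Dw_k$ differ by more than $\delta$. By Theorem \ref{improve}(a), we can arrange at each stage that the finitely many strict inequalities of this kind obtained earlier remain valid.

By \eqref{i1}, $w_k$ and $u_k$ converge uniformly to mutually inverse continuous maps $w$ and $u$. The functions $u_k-\bar u$ have compact support in $\Omega$, and their gradients are bounded by $2L$ by (U2). This gives (a).

By \eqref{i2} and (U2), the sequence $z_k$ is bounded in every $L^q$. A subsequence therefore converges weakly to some $z=(Dw,T)$, and (b) follows. Summing \eqref{i3} gives
\[
|(z-z_k,z_k)_{L^2}|\le2^{1-k}.
\]
Along the subsequence, $\|z_k\|_{L^2}\to\|z\|_{L^2}$, and hence $z_k\to z$ strongly in $L^2$.

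By \eqref{i2}, $d_\K(z)=0$ almost everywhere. The closure of $Z_L$ in $\M\times\Sy$ is contained in $Z$, and $\K$ is closed in $Z$. So $z\in\K$ almost everywhere. Passing to the limit in $\dv T_k+g_{w_k}=0$ by means of \eqref{force} gives \eqref{cauchy}. This proves (c).

Finally, each $U_k$ contains two balls on which the averages of $Dw$ differ by at least $\delta$. This proves (d).
\end{proof}

\end{document}
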